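\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\numberwithin{equation}{section}

\newcommand{\forces}{\Vdash}
\newcommand{\bV}{{\bf V}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bM}{{\bf M}_\lambda}
\newcommand{\gb}{{\mathfrak b}}
\newcommand{\gd}{{\mathfrak d}}
\newcommand{\add}{{\rm add}}
\newcommand{\non}{{\rm non}}
\newcommand{\cov}{{\rm cov}}
\newcommand{\cof}{{\rm cof}}
\newcommand{\cf}{{\rm cf}}
\newcommand{\fil}{{\rm fil}}
\newcommand{\dom}{{\rm dom}}
\newcommand{\lh}{{\rm lh}}
\newcommand{\rest}{{\restriction}}
\newcommand{\conc}{{}^\frown\!}
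\newcommand{\vtl}{\vartriangleleft}
\newcommand{\vare}{\varepsilon}
\newcommand{\name}[1]{\underset{\sim}{#1}}

\begin{document}

\title{Odd's strategies and the meager ideal at successor cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We separate the covering and uniformity numbers of the meager ideal on
${}^\lambda\lambda$ from the bounding and dominating numbers when
$\lambda=\lambda^{<\lambda}$ is a successor cardinal. In particular, CH is
consistent with
$\aleph_2<\gb_{\aleph_1}<\non({\bf M}_{\aleph_1})<\cov({\bf M}_{\aleph_1})
<\gd_{\aleph_1}<2^{\aleph_1}$. No large cardinals are used. This answers a
question of Brendle, Brooke-Taylor, Friedman and Montoya.
\end{abstract}

\maketitle

\section{Introduction}
A version of {\em Cicho\'n's diagram\/} for uncountable regular cardinals
$\lambda$ was developed by Brendle, Brooke-Taylor, Friedman and Montoya
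\cite{BBFM}. Under $\lambda^{<\lambda}=\lambda$, adding Cohen subsets of
$\lambda$ separates the left half of the diagram from the right half. It has
been much harder to separate two cardinals in the same column. Here we do this
for successor cardinals. The cardinals in question are the following.

\begin{definition}
\label{invariants}
\begin{enumerate}
\item The topology of ${}^\lambda\lambda$ is generated by the sets
  $O_s=\{f:s\vtl f\}$ for $s\in{}^{<\lambda}\lambda$. A set is {\em meager\/}
  if it is a union of $\lambda$ nowhere dense sets, and $\bM$ is the ideal of
  meager sets. Its additivity, uniformity, covering number and cofinality are
  $\add(\bM)$, $\non(\bM)$, $\cov(\bM)$ and $\cof(\bM)$.
\item $\gb_\lambda$ and $\gd_\lambda$ are the least sizes of an unbounded and
  of a dominating family in ${}^\lambda\lambda$, ordered by eventual
  domination.
\end{enumerate}
\end{definition}

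\begin{proposition}
[See {\cite[Obs.~17]{BBFM}} and Brendle \cite{Br}]
\label{known}
If $\lambda^{<\lambda}=\lambda$, then $\gb_\lambda\leq\non(\bM)$,
$\cov(\bM)\leq\gd_\lambda$, and
\[\add(\bM)=\min\{\gb_\lambda,\cov(\bM)\},\qquad
\cof(\bM)=\max\{\gd_\lambda,\non(\bM)\}.\]
\end{proposition}

On $\omega$, the uniformity and the covering number of the meager ideal are
characterized by eventually different functions. For a successor
$\lambda=\lambda^{<\lambda}$, the cardinals defined by eventually different
functions are just $\gb_\lambda$ and $\gd_\lambda$, by Hyttinen \cite{Hy} and
Matet and Shelah \cite[Thm 4.6]{MS}. This led to the following question.

\begin{problem}
[{\cite[Question 24]{BBFM}}, see also {\cite[\S 4]{MS}}]
\label{question}
Let $\lambda=2^{<\lambda}$ be a successor cardinal. Must
$\gb_\lambda=\non(\bM)$ and $\gd_\lambda=\cov(\bM)$?
\end{problem}

The assumption $2^{<\lambda}=\lambda$ is essential: without it
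$\cov(\bM)=\lambda^+$ and $\non(\bM)\geq 2^{<\lambda}$, and separations are
easy (see \cite[Obs.~23]{BBFM}). The closest earlier result is Shelah's
consistency of $\cov(\bM)<\gd_\lambda$ for a supercompact $\lambda$
\cite{Sh:945}. Van der Vlugt's survey \cite{vdV} records it as the only known
separation of this kind with $\lambda^{<\lambda}=\lambda$.

We show that both equalities in \ref{question} may fail. For every
$\lambda=\lambda^{<\lambda}$ which is not strongly inaccessible, a cofinality
preserving forcing gives
\[\lambda^+<\add(\bM)=\gb_\lambda<\non(\bM)<\cov(\bM)<\gd_\lambda=\cof(\bM)
<2^\lambda.\]
Starting from GCH, we may prescribe arbitrary regular values in this order, with
any of the inequalities replaced by equality.

The idea comes from the theory of reasonable ultrafilters. Shelah
\cite[Def.~1.4]{Sh:830} associated with an ultrafilter on $\lambda$ a game
between two players, Odd and Even. At an inaccessible $\lambda$, a strategy for
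Odd can be replaced by a single function from $\lambda$ to $\lambda$
\cite[Prop.~1.6]{Sh:830}. Ros{\l}anowski and Shelah \cite{RS} showed that this
may fail at $\omega_1$. In the last section of their paper they repeatedly add
a system of local ultrafilters whose filter contains the sets won by Odd in all
plays considered so far. Our starting point is that such a system makes those
plays a meager set. The gap between strategies and functions is then what allows
us to add many such systems while keeping a given family unbounded.
\medskip

In Section 2 we obtain meager sets from local filters (see \ref{meager}). In
Section 3 we define the forcing, an iteration with partial memory in the spirit
of Shelah \cite{Sh:592}. Section 4 contains the main preservation theorem
(\ref{preserve}). Its proof combines automorphisms with a tree of conditions
like the one in Silver's argument \cite{Si} that $\sigma$--closed forcing adds
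no branches to $\omega_1$--trees, and it needs no sealing of branches. In
Section 5 we compute the cardinals (see \ref{main}, \ref{omegaone}) and we also
answer a question of van der Vlugt on combinatorially meager sets (see
\ref{comb}). Finally, in Section 6 we show that at $\aleph_1$, under CH, the two
equalities displayed above cannot be avoided (see \ref{zfc}). Whether
$\cov(\bM)<\non(\bM)$ is possible there remains open.
\medskip

\noindent{\bf Notation:}\quad We use the following conventions.
\begin{enumerate}
\item {\bf Throughout, $\lambda$ is an uncountable cardinal with
  $\lambda^{<\lambda}=\lambda$.} In particular it is regular. Under this
  assumption the meager ideals on ${}^\lambda\lambda$ and on ${}^\lambda 2$ have
  the same cardinal invariants.
\item The length of a sequence $s$ is $\lh(s)$. We write $s\trianglelefteq t$ if
  $s$ is an initial segment of $t$, and $s\vtl t$ if it is a proper one. Limit
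  ordinals are non-zero.
\item In forcing, $p\leq q$ means that $q$ is stronger than $p$. Names carry a
  tilde below.
\end{enumerate}

\section{Meager sets from local filters}
We first recall the scheme of generating filters from \cite{RS} and the game
from \cite{Sh:830}.

\begin{definition}
\label{local}
\begin{enumerate}
\item A {\em local system\/} is a set $r$ of triples $(\alpha,Z,F)$, where
  $Z\in[\lambda]^{<\lambda}$, $\alpha=\min(Z)$ and $F$ is a proper filter on
  $Z$. We require that $|r|=\lambda$ and that each $\alpha$ is the first entry
  of fewer than $\lambda$ triples. A set $A\subseteq\lambda$ belongs to
  $\fil(r)$ if $A\cap Z\in F$ for all $(\alpha,Z,F)\in r$ with sufficiently
  large $\alpha$.
\item For an unbounded $X\subseteq\lambda$, the local system $r_X$ consists of
  the principal ultrafilters on the sets $\{\alpha\}$, $\alpha\in X$. Thus
  $A\in\fil(r_X)$ if and only if $|X\setminus A|<\lambda$.
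\item Let $D$ be a uniform ultrafilter on $\lambda$. In the game $\Game_D$, Even
  and Odd build an increasing continuous sequence
  $\langle\alpha_i:i<\lambda\rangle$ of ordinals below $\lambda$, each of them
  choosing the terms of the corresponding parity. Even wins if
  $\bigcup_{i<\lambda}[\alpha_{2i+1},\alpha_{2i+2})\in D$.
\end{enumerate}
\end{definition}

\begin{definition}
\label{Uf}
Fix an injection $\sigma:{}^{<\lambda}\lambda\longrightarrow\lambda$. For
$f\in{}^\lambda\lambda$ let $C_f$ be the club of all limit ordinals
$\delta<\lambda$ with $f[\delta]\subseteq\delta$, and let
\[U_f=\bigcup\big\{[\delta,\delta+\sigma(f\rest\delta)]:\delta\in C_f\big\}.\]
\end{definition}

Note that $C_f\subseteq U_f$. One should think of $\sigma$ as a strategy for
Odd.

\begin{observation}
If a uniform ultrafilter $D$ contains all the sets $U_f$, then Odd has a winning
strategy in $\Game_D$.
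\end{observation}

\begin{proof}
For limit $\delta$, let Odd play
$\alpha_{\delta+1}=\alpha_\delta+\sigma(\langle\alpha_i:i<\delta\rangle)+1$. If
$f$ is the resulting play and $\delta\in C_f$, then $\alpha_\delta=\delta$.
Hence $U_f\subseteq\bigcup_{i<\lambda}[\alpha_{2i},\alpha_{2i+1})$.
\end{proof}

\begin{proposition}
\label{meager}
For every local system $r$, the set
\[M(r)=\{f\in{}^\lambda\lambda:U_f\in\fil(r)\}\]
is meager.
\end{proposition}

\begin{proof}
For $\vare<\lambda$, let $M_\vare$ consist of those $f$ for which
$U_f\cap Z\in F$ whenever $(\alpha,Z,F)\in r$ and $\alpha\geq\vare$. Then
$M(r)=\bigcup_{\vare<\lambda}M_\vare$, so it is enough to show that each
$M_\vare$ is nowhere dense.

Given $s\in{}^{<\lambda}\lambda$, pick $(\alpha,Z,F)\in r$ such that
$\alpha\geq\vare$ and $\alpha>\delta+\sigma(s\rest\delta)$ for all
$\delta\leq\lh(s)$. Let $t=s\conc\langle\sup(Z)\rangle$ and suppose $f\in O_t$.
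Every $\delta\in C_f$ satisfies $\delta\leq\lh(s)$ or $\delta>\sup(Z)$.
Therefore $U_f\cap Z=\emptyset$ and $f\notin M_\vare$.
\end{proof}

If $\lambda$ is strongly inaccessible, then $\sigma$ is bounded on each set
${}^\delta\delta$. Otherwise it is unbounded on ${}^\delta\delta$ for all large
$\delta$, so the interval of $U_f$ which starts at $\delta$ can be made as long
as we wish by varying $f\rest\delta$. This is the freedom exploited in Section
4.

\section{The forcing}
In Sections 3--5 we assume the following.
\begin{enumerate}
\item[$(\boxplus)_1$] $\lambda=\lambda^{<\lambda}$ is not strongly inaccessible.
\item[$(\boxplus)_2$] $\lambda<\theta_1\leq\theta_2\leq\theta_3\leq\theta_4$ are
  cardinals, and $\theta_1,\theta_2$ are regular.
\item[$(\boxplus)_3$] $\cf([\theta_3]^{<\theta_2},\subseteq)=\theta_3$ and
  $\cf([\theta_4]^{<\theta_1},\subseteq)=\theta_4$.
\end{enumerate}
The forcing adds generic functions of three kinds: Cohen functions (${\bf c}$),
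dominating functions (${\bf d}$), and functions coding local systems whose
filters contain Odd's sets (${\bf o}$). The third kind is a simplified form of
the forcing ${\mathbb Q}^{\rm bd}$ of \cite{RS}, with principal local
ultrafilters.

\begin{definition}
\label{coordinates}
\begin{enumerate}
\item A {\em coordinate\/} is a quadruple $x=(k_x,\xi_x,a_x,b_x)$, where
\[k_x\in\{{\bf c},{\bf d},{\bf o}\},\quad\xi_x<\theta_2,\quad
a_x\in[\theta_4]^{<\theta_1},\quad b_x\in[\theta_3]^{<\theta_2}.\]
We call $k_x$ its {\em kind\/} and $\xi_x$ its {\em level}.
\item For $\xi\leq\theta_2$ and $b\subseteq\theta_3$, let $L^b_\xi$ be the set of
  coordinates $x$ with $\xi_x<\xi$ and $b_x\subseteq b$.
\item Let $g\in{}^\lambda\lambda$ and $i,y<\lambda$. We say that {\em $y$ obeys
  $g$ at $(x,i)$\/} if either
  \begin{itemize}
  \item $k_x={\bf d}$ and $y\geq g(i)$, or
  \item $k_x={\bf o}$, and $y=0$ or $i\in U_g$.
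  \end{itemize}
\item A {\em nice name\/} for a function from $\lambda$ to a set $Y\in\bV$ is a
  sequence $\langle h_i:i<\lambda\rangle$, where each $h_i$ maps a maximal
  antichain into $Y$. It is interpreted in the usual way.
\end{enumerate}
\end{definition}

\begin{definition}
\label{forcing}
By induction on $\xi\leq\theta_2$ we define forcing notions $\bbP^b_\xi$ for all
$b\subseteq\theta_3$, and {\em supports\/} $S(\cdot)\subseteq\theta_4$ of their
conditions and nice names. For a coordinate $x$ we write $\bbP_x$ for
$\bbP^{b_x}_{\xi_x}$, and $p\rest x$ for $p\rest L^{b_x}_{\xi_x}$.

\noindent{\bf A condition} in $\bbP^b_\xi$ is a function $p$ such that
$\dom(p)\subseteq L^b_\xi$, $|\dom(p)|<\lambda$, and $p(x)=(s^p_x,F^p_x)$ for
$x\in\dom(p)$, where
\begin{enumerate}
\item[$(\alpha)$] $s^p_x\in{}^{<\lambda}\lambda$ (this is the {\em stem\/} of $p$
  at $x$),
\item[$(\beta)$] $F^p_x$ is a set of fewer than $\lambda$ nice $\bbP_x$--names
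  for members of ${}^\lambda\lambda$,
\item[$(\gamma)$] if $k_x={\bf c}$ then $F^p_x=\emptyset$, and if $k_x={\bf d}$
  then $S(\name{g})\subseteq a_x$ for all $\name{g}\in F^p_x$.
\end{enumerate}
The members of the sets $F^p_x$ are said to {\em occur in $p$}.

\noindent{\bf The order} is given by: $p\leq q$ if and only if
$\dom(p)\subseteq\dom(q)$ and for every $x\in\dom(p)$,
\begin{enumerate}
\item[(i)] $s^p_x\trianglelefteq s^q_x$ and $F^p_x\subseteq F^q_x$,
\item[(ii)] if $\name{g}\in F^p_x$ and $\lh(s^p_x)\leq i<\lh(s^q_x)$, then
\[q\rest x\forces_{\bbP_x}\mbox{`` $s^q_x(i)$ obeys $\name{g}$ at $(x,i)$ ''.}\]
\end{enumerate}

\noindent{\bf The support} of a condition $p$ is the union of the sets $a_x$ for
$x\in\dom(p)$ and the sets $S(\name{g})$ for $\name{g}$ occurring in $p$. The
support of a nice name is the union of the supports of the conditions in its
antichains.

We put $\bbP_\xi=\bbP^{\theta_3}_\xi$, $p\rest\xi=p\rest L^{\theta_3}_\xi$ and
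$\bbP=\bbP_{\theta_2}$.
\end{definition}

Restriction to any $L^b_\xi$ preserves the order, and it follows by induction
that the order is transitive. Also, $p\leq q$ implies $S(p)\subseteq S(q)$.

Suppose that $A$ is a set of fewer than $\lambda$ conditions, and that at each
coordinate the stems of members of $A$ are comparable. Then $\bigsqcup A$ denotes
the condition obtained by taking the union of the domains and, at each
coordinate, the union of the stems and the union of the sets of names. Directly
from the definition, every upper bound of $A$ is above $\bigsqcup A$.

\begin{proposition}
\label{basic}
Let $\xi\leq\theta_2$, $b\subseteq\theta_3$, and let $A\subseteq\bbP^b_\xi$ have
size $<\lambda$.
\begin{enumerate}
\item If any two members of $A$ have equal stems at their common coordinates, or
  if $A$ is directed, then $\bigsqcup A$ is an upper bound of $A$.
\item $\bbP^b_\xi$ is $({<}\lambda)$--directed complete and satisfies the
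  $\lambda^+$--cc. All supports have size $<\theta_1$.
\item If $p\in\bbP$, $q\in\bbP^b_\xi$ and $p\rest L^b_\xi\leq q$, then
  $p\sqcup q$ is above $p$ and $q$. Hence $\bbP^b_\xi$ is a complete subforcing
  of $\bbP$, with projection $p\mapsto p\rest L^b_\xi$.
\item Every nice $\bbP$--name is a nice $\bbP^{b'}_{\xi'}$--name for some
  $\xi'<\theta_2$ and $b'\in[\theta_3]^{<\theta_2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1)\quad In the first case no stem is extended, so \ref{forcing}(ii) is vacuous.
Suppose $A$ is directed and let $q=\bigsqcup A$. We verify \ref{forcing}(ii) for
all $p\in A$ by induction on the level of $x$. If $\name{g}\in F^p_x$ and
$\lh(s^p_x)\leq i<\lh(s^q_x)$, pick $p'\in A$ above $p$ with $i<\lh(s^{p'}_x)$.
Then $p'\rest x$ forces the required statement, and $p'\rest x\leq q\rest x$ by
the inductive hypothesis.
\medskip

\noindent (2)\quad Completeness follows from (1). The chain condition follows
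from (1) and the $\Delta$--system lemma, as $\lambda^{<\lambda}=\lambda$. So a
nice name involves at most $\lambda$ conditions. Since $\theta_1>\lambda$ is
regular, the bound on supports follows by induction.
\medskip

\noindent (3)\quad The condition $p\sqcup q$ agrees with $q$ on $L^b_\xi$ and
with $p$ elsewhere. If $x\in L^b_\xi$, then $(p\sqcup q)\rest x=q\rest x$, so
\ref{forcing}(ii) holds at $x$ because $p\rest L^b_\xi\leq q$. At other
coordinates no stem is extended.
\medskip

\noindent (4)\quad This follows from (2), (3) and the regularity of
$\theta_2>\lambda$.
\end{proof}

In particular, $\bbP$ preserves cofinalities and adds no sequences of length
$<\lambda$. We will often use the following consequence of \ref{basic}(3). If $p$
forces a statement about $\bbP^b_\xi$--names which is absolute between the two
extensions, then $p\rest L^b_\xi$ already forces it.

For a coordinate $x$, let $\name{\eta}_x$ name the union of the stems at $x$ of
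the conditions in the generic filter.

\begin{proposition}
\label{generics}
Let $x$ be a coordinate.
\begin{enumerate}
\item For $\gamma<\lambda$, the conditions whose stem at $x$ has length at least
  $\gamma$ form an open dense set. So
  $\forces\name{\eta}_x\in{}^\lambda\lambda$.
\item If $k_x={\bf d}$ and $\name{g}$ is a nice $\bbP_x$--name for a member of
  ${}^\lambda\lambda$ with $S(\name{g})\subseteq a_x$, then $\name{\eta}_x$ is
  forced to dominate $\name{g}$ eventually.
\item If $k_x={\bf o}$, then it is forced that
  $X_x=\{i<\lambda:\name{\eta}_x(i)\neq 0\}$ is unbounded and that
  ${}^\lambda\lambda\cap\bV^{\bbP_x}\subseteq M(r_{X_x})$.
\item If $k_x={\bf c}$ and $x\notin L^b_\xi$, then $\name{\eta}_x$ is forced to
  be Cohen generic for ${}^{<\lambda}\lambda$ over $\bV^{\bbP^b_\xi}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Any condition can be strengthened by adding $x$ to its domain, or by adding to
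the set of names at $x$ a name allowed by \ref{forcing}. So let $p\in\bbP$ and
$x\in\dom(p)$.

For (1) in the case $k_x={\bf d}$, find $q\geq p\rest x$ in $\bbP_x$ deciding
$\name{g}\rest\gamma$ for all $\name{g}\in F^p_x$. Then extend the stem of
$p\sqcup q$ at $x$ by large enough values. For the other two kinds, extend the
stem by zeros. Now (2) follows.

For (3), note that $\bigcap\{C_{\name{g}}:\name{g}\in F^p_x\}$ is forced to be a
club. So there are arbitrarily large $\delta\geq\lh(s^p_x)$ which some
$q\geq p\rest x$ in $\bbP_x$ forces into this club. The stem of $p\sqcup q$ at
$x$ may be extended by zeros up to $\delta$, followed by $1$ at $\delta$. Thus
$X_x$ is unbounded. Moreover, if $\name{g}\in F^p_x$, then $p$ forces
$X_x\setminus\lh(s^p_x)\subseteq U_{\name{g}}$.

For (4), let $\name{E}$ be a $\bbP^b_\xi$--name for a dense subset of
${}^{<\lambda}\lambda$. Find $q\geq p\rest L^b_\xi$ in $\bbP^b_\xi$ and
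$t\trianglerighteq s^p_x$ with $q\forces t\in\name{E}$. Then extend the stem of
$p\sqcup q$ at $x$ to $t$.
\end{proof}

Let $\pi$ be a permutation of $\theta_4$. It acts on coordinates by
$\pi(k,\xi,a,b)=(k,\xi,\pi[a],b)$. By induction on levels it also acts on
conditions and nice names: $\dom(\pi p)=\{\pi x:x\in\dom(p)\}$,
\[(\pi p)(\pi x)=\big(s^p_x,\{\pi\name{g}:\name{g}\in F^p_x\}\big),\]
and $\pi\name{g}$ is obtained by applying $\pi$ to the conditions in the
antichains of $\name{g}$. The same induction gives the following.

\begin{observation}
\label{symmetry}
This is a group action by automorphisms on each $\bbP^b_\xi$, and
$S(\pi p)=\pi[S(p)]$. The condition $\pi p$ depends only on $p$ and
$\pi\rest S(p)$. The same statements hold for nice names.
\end{observation}

\section{Keeping the Cohen functions unbounded}
For $\gamma<\theta_4$ let $z_\gamma$ be the coordinate
$({\bf c},0,\{\gamma\},\emptyset)$, and let
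$\name{c}_\gamma=\name{\eta}_{z_\gamma}$. Coordinates of kind ${\bf o}$ put all
of these functions into one meager set. Nevertheless, they retain a weak form of
genericity.

\begin{theorem}
\label{preserve}
Let $\name{f}$ be a nice $\bbP$--name for a function from $\lambda$ to
${}^{<\lambda}\lambda$, and let $\gamma\in\theta_4\setminus S(\name{f})$. Then
\[\forces_{\bbP}\mbox{`` }
(\name{c}_\gamma\rest\delta)\conc\name{f}(\delta)\vtl\name{c}_\gamma
\mbox{ for unboundedly many }\delta<\lambda\mbox{ ''.}\]
\end{theorem}

\begin{proof}
Let $p\in\bbP$ and $\delta_0<\lambda$. We will find $\delta>\delta_0$ and a
condition above $p$ which forces the statement for this $\delta$. We may assume
that $z_\gamma\in\dom(p)$ and that all stems of $p$ have length at most
$\delta_0$.

Put $u=S(\name{f})$, and let $\Pi$ be the group of permutations of $\theta_4$
which fix $u$ pointwise. Thus $\pi\name{f}=\name{f}$ for $\pi\in\Pi$. We use the
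following terminology.
\begin{itemize}
\item A coordinate $x$ is {\em central\/} if $a_x\subseteq u$. Central
  coordinates are fixed by $\Pi$, and $z_\gamma$ is not central.
\item Two conditions are {\em twins\/} if their domains contain the same central
  coordinates and they have the same stems there. For $\pi\in\Pi$, the conditions
  $q$ and $\pi q$ are twins.
\item Conditions $q,q'$ are {\em apart\/} if $S(q)\cap S(q')\subseteq u$. Then
  all their common coordinates are central. So by \ref{basic}(1), if they are
  also twins, then $q\sqcup q'$ is above both.
\item A {\em family\/} is a system $\langle q_i:i\in I\rangle$ of pairwise twins
  with $0<|I|<\lambda$. Families with the same index set are ordered pointwise.
\end{itemize}
By \ref{basic}(1), an increasing sequence of fewer than $\lambda$ families has
an upper bound, obtained by applying $\bigsqcup$ at each index.

Supports have size $<\theta_1\leq\theta_4$. So for all $q,q'$ there is
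$\pi\in\Pi$ such that $\pi q'$ is apart from $q$. Choosing permutations one at a
time, we get:
\begin{enumerate}
\item[$(*)_1$] if $\langle q_j:j\in I\rangle$ is a family and $i\in I$, then
  there are $\pi_j\in\Pi$ (for $j\in I$) such that $\pi_i$ is the identity and
  the conditions $\pi_jq_j$ are pairwise apart. The condition
  $\bigsqcup_{j\in I}\pi_jq_j$ is above all of them and is their twin.
\end{enumerate}

Let $q,q'$ be twins, and let $\name{g}$ be a nice name for a member of
${}^\lambda\lambda$ with $S(\name{g})\subseteq S(q)\cap S(q')$.
\begin{itemize}
\item We say that $q,q'$ {\em separate\/} $\name{g}$ if, for some
  $\alpha<\lambda$, they force two different values for $\name{g}(\alpha)$.
\item We say that $q,q'$ {\em identify\/} $\name{g}$ if
\[\pi q\sqcup\pi'q'\forces\pi\name{g}=\pi'\name{g}\]
whenever $\pi,\pi'\in\Pi$ and $\pi q,\pi'q'$ are apart.
\end{itemize}
Both relations are symmetric in $q,q'$, and both persist when $q,q'$ are replaced
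by stronger twins. If $S(\name{g})\subseteq u$, then $q,q'$ identify $\name{g}$
by \ref{symmetry}. We also have:
\begin{enumerate}
\item[$(*)_2$] to show that $q,q'$ identify $\name{g}$, it is enough to check one
  pair $\pi,\pi'\in\Pi$ for which $\pi q,\pi'q'$ are apart.
\end{enumerate}
Indeed, let $\rho,\rho'$ be another such pair. The map which is the identity on
$u$, is $\rho\pi^{-1}$ on $\pi[S(q)]$ and is $\rho'(\pi')^{-1}$ on $\pi'[S(q')]$
is a well defined injection. Its domain has size $<\theta_4$, so it extends to a
member of $\Pi$. By \ref{symmetry}, this automorphism carries the statement for
$\pi,\pi'$ to the statement for $\rho,\rho'$.

\begin{claim}
\label{step}
Let $\langle q_j:j\in I\rangle$ be a family and let $i\in I$.
\begin{enumerate}
\item For every dense $E\subseteq\bbP$ there is a stronger family
  $\langle q'_j:j\in I\rangle$ with $q'_i\in E$.
\item If $k\in I\setminus\{i\}$ and $\name{g}$ occurs in both $q_i$ and $q_k$,
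  then there is a stronger family $\langle q'_j:j\in I\rangle$ such that
  $q'_i,q'_k$ identify or separate $\name{g}$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the Claim]
Take $\pi_j$ as in $(*)_1$ and let $q^*=\bigsqcup_{j\in I}\pi_jq_j$. Note that if
$q\geq q^*$, then $\pi_j^{-1}q$ is a twin of $q$ and $\pi_j^{-1}q\geq q_j$.
\medskip

\noindent (1)\quad Choose $q\in E$ above $q^*$ and put $q'_j=\pi_j^{-1}q$.
\medskip

\noindent (2)\quad Pick $\pi\in\Pi$ such that $\pi q_k$ is apart from $q^*$. If
$q^*\sqcup\pi q_k\forces\name{g}=\pi\name{g}$, then $q^*,q_k$ identify $\name{g}$
by $(*)_2$. In this case replace $q_i$ by $q^*$ and leave the other conditions
unchanged.

Otherwise there are $q\geq q^*\sqcup\pi q_k$, $\alpha<\lambda$ and $y\neq y'$
such that $q$ forces $\name{g}(\alpha)=y$ and $(\pi\name{g})(\alpha)=y'$. Put
$q'_k=\pi^{-1}q$, and put $q'_j=\pi_j^{-1}q$ for $j\neq k$. This is a stronger
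family. Since $q'_i=q$ and $q'_k\forces\name{g}(\alpha)=y'$, the conditions
$q'_i,q'_k$ separate $\name{g}$.
\end{proof}

Let $\kappa$ be the least cardinal with $2^\kappa\geq\lambda$. By $(\boxplus)_1$
we have $\kappa<\lambda=2^\kappa$. As $\lambda$ is regular, the tree
${}^{<\kappa}2$ has size $<\lambda$.

\begin{claim}
\label{tree}
There are conditions $\langle q_t:t\in{}^{<\kappa}2\rangle$ and an increasing
continuous sequence $\langle\delta_\vare:\vare<\kappa\rangle$ of ordinals below
$\lambda$, starting with $\delta_0$, such that for all $\vare<\kappa$ and
$t\in{}^\vare2$:
\begin{enumerate}
\item[(a)] $q_{\langle\rangle}=p$, and $q_{t'}\leq q_t$ for $t'\vtl t$;
\item[(b)] $\langle q_{t'}:t'\in{}^\vare2\rangle$ is a family, and all stems of
  its members have length at most $\delta_\vare$;
\item[(c)] if $x\in\dom(q_t)$ and $\ell<2$, then the stem of
  $q_{t\conc\langle\ell\rangle}$ at $x$ has length at least $\delta_\vare$;
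\item[(d)] if $\name{g}$ occurs in $q_t$ and $\ell<2$, then
  $q_{t\conc\langle\ell\rangle}$ decides $\name{g}\rest\delta_\vare$, and all the
  decided values of this restriction are below $\delta_{\vare+1}$;
\item[(e)] if $\name{g}$ occurs in $q_t$, then
  $q_{t\conc\langle0\rangle},q_{t\conc\langle1\rangle}$ either identify
  $\name{g}$, or separate it at some $\alpha<\delta_{\vare+1}$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the Claim]
At a limit stage $\vare$ put $q_t=\bigsqcup_{\zeta<\vare}q_{t\rest\zeta}$. The
central stems of $q_{t\rest\zeta}$ depend only on $\zeta$, so we get a family.

At a successor stage $\vare+1$, start with the family in which both immediate
successors of $t$ carry $q_t$. Leaving aside the bounds involving
$\delta_{\vare+1}$, clauses (c)--(e) make fewer than $\lambda$ demands. Each of
them can be met by \ref{step} (remember \ref{basic}(2) and \ref{generics}(1)),
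and it stays met in all stronger families. So we meet them one after another,
taking upper bounds at limit steps. Then we choose $\delta_{\vare+1}$ large
enough.
\end{proof}

Let $\delta=\sup_{\vare<\kappa}\delta_\vare$, a limit ordinal below $\lambda$.
For $\nu\in{}^\kappa2$ put $q_\nu=\bigsqcup_{\vare<\kappa}q_{\nu\rest\vare}$. By
\ref{tree}(b)--(d):
\begin{enumerate}
\item[$(*)_3$] the conditions $q_\nu$ are pairwise twins, and all their stems
  have length exactly $\delta$;
\item[$(*)_4$] if $\name{g}$ occurs in $q_\nu$, then $q_\nu$ forces
  $\name{g}\rest\delta$ to equal some $\name{g}^\nu\in{}^\delta\delta$ from
  $\bV$.
\end{enumerate}

Choose $T\subseteq{}^\kappa2$ of size $<\lambda$ such that every
$t\in{}^{<\kappa}2$ has an extension in $T$. By $(*)_1$ there are
$\pi_\tau\in\Pi$ (for $\tau\in T$), a condition $p^*$ and
$w\in{}^{<\lambda}\lambda$ such that
\begin{enumerate}
\item[$(*)_5$] $\pi_\tau q_\tau\leq p^*$ for all $\tau\in T$, and
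  $p^*\forces\name{f}(\delta)=w$.
\end{enumerate}
Let $\delta^*<\lambda$ be above the lengths of all stems of $p^*$.

Say that $\nu\in{}^\kappa2$ is {\em bad\/} if there are $t\vtl\nu$ and a name
$\name{g}$ occurring in $q_t$ such that
\begin{itemize}
\item there is no $t'$ with $t\trianglelefteq t'\vtl\nu$ for which
  $q_{t'\conc\langle0\rangle},q_{t'\conc\langle1\rangle}$ identify $\name{g}$,
  and
\item $\sigma(\name{g}^\nu)<\delta^*$.
\end{itemize}

\begin{claim}
\label{good}
Some $\nu\in{}^\kappa2$ is not bad.
\end{claim}

\begin{proof}[Proof of the Claim]
Suppose that $\nu\neq\nu'$ are bad, with the same witnesses $t,\name{g}$. Let
$t'\trianglerighteq t$ be their longest common initial segment. The conditions
$q_{t'\conc\langle0\rangle},q_{t'\conc\langle1\rangle}$ do not identify
$\name{g}$, so by \ref{tree}(e) they separate it below $\delta$. Hence
$\name{g}^\nu\neq\name{g}^{\nu'}$, and so
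$\sigma(\name{g}^\nu)\neq\sigma(\name{g}^{\nu'})$.

Thus a bad $\nu$ is determined by the triple
$(t,\name{g},\sigma(\name{g}^\nu))$. There are fewer than $\lambda$ such triples,
while $2^\kappa=\lambda$.
\end{proof}

Fix $\nu$ which is not bad. Pick $\pi\in\Pi$ such that $\pi p^*$ is apart from
$q_\nu$, and replace $p^*$ by $\pi p^*$ and each $\pi_\tau$ by $\pi\pi_\tau$.
Since $\pi\name{f}=\name{f}$, this preserves $(*)_5$, and it does not change the
lengths of stems. So we may assume that {\em $p^*$ and $q_\nu$ are apart}.

Now all common coordinates of $p^*$ and $q_\nu$ are central. By $(*)_3$ and
$(*)_5$, at these coordinates the stems of $p^*$ extend those of $q_\nu$. Hence
$p^+=p^*\sqcup q_\nu$ is a condition. It has the same stems as $p^*$ on
$\dom(p^*)$, so $p^*\leq p^+$.

\begin{claim}
\label{amalgam}
$q_\nu\leq p^+$.
\end{claim}

\begin{proof}[Proof of the Claim]
We verify \ref{forcing}(ii) at $x\in\dom(q_\nu)$ by induction on $\xi=\xi_x$. So
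we assume that $q_\nu\rest\xi\leq p^+\rest\xi$. If $x\notin\dom(p^*)$, the stem
at $x$ is not extended and there is nothing to check. Otherwise $x$ is central.
Let $\name{g}\in F^{q_\nu}_x$ and $\delta\leq i<\lh(s^{p^*}_x)$. By
\ref{basic}(3) it is enough to show that
\begin{enumerate}
\item[$(\odot)$] $p^+\rest\xi\forces_{\bbP_\xi}$`` $s^{p^*}_x(i)$ obeys
  $\name{g}$ at $(x,i)$ ''.
\end{enumerate}
Pick $t\vtl\nu$ such that $x\in\dom(q_t)$ and $\name{g}\in F^{q_t}_x$.
\medskip

\noindent{\sc Case A:}\quad For some $t'$ with $t\trianglelefteq t'\vtl\nu$, the
conditions $q_{t'\conc\langle0\rangle},q_{t'\conc\langle1\rangle}$ identify
$\name{g}$.\\
Let $t_0,t_1$ be the two immediate successors of $t'$, with $t_0\vtl\nu$. Choose
$\tau\in T$ extending $t_1$. Since $q_{t_0}\leq q_\nu$ and
$\pi_\tau q_{t_1}\leq p^*$, the conditions $q_{t_0}$ and $\pi_\tau q_{t_1}$ are
apart. Therefore
\[q_{t_0}\sqcup\pi_\tau q_{t_1}\forces\name{g}=\pi_\tau\name{g}.\]
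Both names are $\bbP_\xi$--names, so the equality is forced by the restriction of
this condition to $\xi$. That restriction is below $p^+\rest\xi$, by the
inductive hypothesis and $p^*\leq p^+$. Hence
$p^+\rest\xi\forces\name{g}=\pi_\tau\name{g}$.

As $x$ is central, $\pi_\tau\name{g}\in F^{\pi_\tau q_\tau}_x$, and the stem of
$\pi_\tau q_\tau$ at $x$ has length $\delta$. Since $\pi_\tau q_\tau\leq p^*$,
the condition $p^*\rest x$ forces that $s^{p^*}_x(i)$ obeys $\pi_\tau\name{g}$ at
$(x,i)$. This gives $(\odot)$.
\medskip

\noindent{\sc Case B:}\quad Not Case A.\\
Then $S(\name{g})\not\subseteq u$. As $a_x\subseteq u$, clause
\ref{forcing}$(\gamma)$ implies that $k_x={\bf o}$. Since $\nu$ is not bad, we
have $\sigma(\name{g}^\nu)\geq\delta^*$. By $(*)_4$, the condition
$q_\nu\rest\xi$ forces that $\delta\in C_{\name{g}}$ and
\[i\in[\delta,\delta+\sigma(\name{g}^\nu)]\subseteq U_{\name{g}}.\]
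So it forces that every value obeys $\name{g}$ at $(x,i)$, and $(\odot)$ follows
from the inductive hypothesis.
\end{proof}

Thus $p^+\geq p$ and $p^+\forces\name{f}(\delta)=w$. The coordinate $z_\gamma$
belongs to $\dom(q_\nu)$ and is not central, so $z_\gamma\notin\dom(p^*)$.
Therefore the stem of $p^+$ at $z_\gamma$ has length exactly $\delta$. This
coordinate is of kind ${\bf c}$, so we may append $w$ to its stem. The resulting
condition forces
$(\name{c}_\gamma\rest\delta)\conc\name{f}(\delta)\vtl\name{c}_\gamma$, as
required.
\end{proof}

\section{Separating the cardinals}
We can now state the main result.

\begin{theorem}
\label{main}
Assume $(\boxplus)_1$--$(\boxplus)_3$. Then $\bbP$ is a $({<}\lambda)$--directed
complete $\lambda^+$--cc forcing notion, and it forces $\lambda^{<\lambda}=\lambda$
and
\[\add(\bM)=\gb_\lambda=\theta_1,\quad\non(\bM)=\theta_2,\quad
\cov(\bM)=\theta_3,\quad\gd_\lambda=\cof(\bM)=\theta_4.\]
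If in addition $\theta_4\leq2^\lambda=(2^\lambda)^{<\theta_2}$, then $\bbP$ does
not change the value of $2^\lambda$.
\end{theorem}

\begin{proof}
By \ref{basic}(2), cofinalities and $\lambda^{<\lambda}=\lambda$ are preserved.
In $\bV$ fix cofinal families ${\mathcal A}\subseteq[\theta_4]^{<\theta_1}$ and
${\mathcal B}\subseteq[\theta_3]^{<\theta_2}$ of sizes $\theta_4$ and $\theta_3$,
respectively. Every member of ${}^\lambda\lambda$ in the extension has a nice
name. By \ref{basic}(2,4), this is a $\bbP^b_\xi$--name with support included in
$a$, for some $\xi<\theta_2$, $b\in{\mathcal B}$ and $a\in{\mathcal A}$. For a
sequence of fewer than $\theta_2$ names we can find a common pair $(\xi,b)$. For
fewer than $\theta_1$ names we can also find a common $a$.
\medskip

\noindent{\sc Step 1:}\quad $\theta_1\leq\gb_\lambda$ and
$\gd_\lambda\leq\theta_4$.\\
By \ref{generics}(2), any family of fewer than $\theta_1$ functions is dominated
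by one of the functions $\eta_{({\bf d},\xi,a,b)}$ with $\xi<\theta_2$,
$a\in{\mathcal A}$, $b\in{\mathcal B}$. There are at most $\theta_4$ of these.
\medskip

\noindent{\sc Step 2:}\quad $\theta_2\leq\non(\bM)$ and
$\cov(\bM)\leq\theta_3$.\\
By \ref{generics}(3), any set of fewer than $\theta_2$ functions is included in
one of the sets $M(r_{X_x})$, where $x=({\bf o},\xi,\emptyset,b)$,
$\xi<\theta_2$, $b\in{\mathcal B}$. These sets are meager by \ref{meager}, and
there are at most $\theta_3$ of them.
\medskip

\noindent{\sc Step 3:}\quad $\non(\bM)\leq\theta_2$ and
$\theta_3\leq\cov(\bM)$.\\
For $\beta<\theta_3$ let $e_\beta=\eta_{({\bf c},0,\emptyset,\{\beta\})}$. A
meager set in the extension is covered by $\lambda$ closed nowhere dense sets.
The sequence of their codes lies in the $\bbP^b_\xi$--extension for some
$\xi<\theta_2$ and $b\in{\mathcal B}$. By \ref{generics}(4), the meager set omits
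$e_\beta$ for all $\beta\notin b$. So every meager set contains $e_\beta$ for
fewer than $\theta_2$ indices $\beta$. Consequently $\{e_\beta:\beta<\theta_2\}$
is not meager. Also, fewer than $\theta_3$ meager sets cannot contain all the
$e_\beta$; if $\theta_2=\theta_3$, this uses the regularity of $\theta_2$.
\medskip

\noindent{\sc Step 4:}\quad $\gb_\lambda\leq\theta_1$ and
$\theta_4\leq\gd_\lambda$.\\
Given $g\in{}^\lambda\lambda$ in the extension, apply \ref{preserve} to a nice
name for the function $\delta\mapsto\langle g(\delta)+1\rangle$. It shows that
$g$ eventually dominates $c_\gamma$ for fewer than $\theta_1$ indices $\gamma$.
As in Step 3, the family $\{c_\gamma:\gamma<\theta_1\}$ is unbounded, and no
family of size $<\theta_4$ is dominating.
\medskip

The values of $\add(\bM)$ and $\cof(\bM)$ now follow from \ref{known}. Finally,
let $\mu=2^\lambda$ and assume $\theta_4\leq\mu=\mu^{<\theta_2}$. Then there are
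at most $\mu$ coordinates. By induction on $\xi\leq\theta_2$, there are at most
$\mu$ conditions in $\bbP_\xi$ and at most $\mu$ nice $\bbP_\xi$--names for
members of ${}^\lambda\lambda$. So $2^\lambda=\mu$ in the extension.
\end{proof}

\begin{corollary}
\label{omegaone}
Assume GCH. Let $\lambda$ be a successor cardinal and let
$\lambda<\theta_1\leq\theta_2\leq\theta_3\leq\theta_4\leq\mu$ be regular. Then in
a cofinality preserving extension, $\lambda^{<\lambda}=\lambda$,
$2^\lambda=\mu$, and the equalities of \ref{main} hold. In particular, if ZFC is
consistent, then so is ZFC + CH together with
\[\gb_{\aleph_1}=\aleph_3,\quad\non({\bf M}_{\aleph_1})=\aleph_4,\quad
\cov({\bf M}_{\aleph_1})=\aleph_5,\quad\gd_{\aleph_1}=\aleph_6,\quad
2^{\aleph_1}=\aleph_7.\]
\end{corollary}

\begin{proof}
GCH implies $(\boxplus)_1$ and $(\boxplus)_3$. Add $\mu$ Cohen subsets of
$\lambda$. This forcing is $({<}\lambda)$--complete and $\lambda^+$--cc, so it
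preserves both statements, and it forces $2^\lambda=\mu=\mu^{<\theta_2}$. Now
apply \ref{main}.
\end{proof}

This answers both parts of Problem \ref{question} in the negative.

Following Blass, Hyttinen and Zhang (see \cite[Def.~13]{BBFM}), a set
$A\subseteq{}^\lambda2$ is {\em combinatorially meager\/} if there are
$y\in{}^\lambda2$ and a partition of $\lambda$ into bounded intervals such that no
member of $A$ agrees with $y$ on $\lambda$ many of the intervals. Let
$\bM^{\rm comb}$ be the family of these sets. Van der Vlugt
\cite[Question 2.3]{vdV} asked whether its uniformity or its covering number can
differ from that of $\bM$ when $\lambda$ is not inaccessible. Both can.

\begin{corollary}
\label{comb}
$\bbP$ forces $\non(\bM^{\rm comb})\leq\theta_1$ and
$\cov(\bM^{\rm comb})\geq\theta_4$. So if $\theta_1<\theta_2$ and
$\theta_3<\theta_4$, then it forces
\[\non(\bM^{\rm comb})<\non(\bM)\quad\mbox{ and }\quad
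\cov(\bM)<\cov(\bM^{\rm comb}).\]
\end{corollary}

\begin{proof}
Work in the extension and let $c'_\gamma(i)=\min\{c_\gamma(i),1\}$. Given $y$ and
an interval partition, let $f(\delta)$ list the values of $y$ from $\delta$ to
the end of the first interval lying entirely above $\delta$. By \ref{preserve},
for all but fewer than $\theta_1$ indices $\gamma$, the function $c'_\gamma$
agrees with $y$ on $\lambda$ many intervals. Now argue as in Step 4 of the proof
of \ref{main}.
\end{proof}

\section{A restriction provable in ZFC}
In our models $\add(\bM)=\gb_\lambda$ and $\cof(\bM)=\gd_\lambda$. We show that
this is unavoidable at $\aleph_1$ under CH, and at all successors of regular
cardinals under GCH. We have not seen this statement in print. The proof uses
twice the fact, familiar from \cite{Hy} and \cite{MS}, that at a successor
cardinal a dominating function gives a slalom of constant width.

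\begin{theorem}
\label{zfc}
Assume that $\kappa=\kappa^{<\kappa}$ is infinite and $\lambda=\kappa^+=2^\kappa$.
Then $\gb_\lambda\leq\cov(\bM)$ and $\non(\bM)\leq\gd_\lambda$. Consequently,
$\add(\bM)=\gb_\lambda$ and $\cof(\bM)=\gd_\lambda$.
\end{theorem}

\begin{proof}
Let $Q={}^{<\lambda}\lambda$ and let $Y$ be a set of size $\lambda$. A {\em
slalom\/} is a function $\varphi:Q\longrightarrow[Y]^{\leq\kappa}$. It {\em
captures\/} $G:Q\longrightarrow Y$ if $G(s)\in\varphi(s)$ for all sufficiently
long $s$. Identify both $Q$ and $Y$ with $\lambda=\kappa^+$. Then each
$h\in{}^\lambda\lambda$ gives the slalom $s\mapsto h(s)+1$, which captures all
functions eventually dominated by $h$. Hence:
\begin{enumerate}
\item[$(\circledast)_1$] any fewer than $\gb_\lambda$ functions from $Q$ to $Y$
  are captured by one slalom, and there are $\gd_\lambda$ slaloms such that every
  function from $Q$ to $Y$ is captured by one of them.
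\end{enumerate}

Let $M=\bigcup_{\alpha<\lambda}N_\alpha$, where each $N_\alpha$ is nowhere dense.
Choose $G_M:Q\longrightarrow Q$ such that $s\vtl G_M(s)$ and $O_{G_M(s)}$ is
disjoint from $N_\alpha$ for all $\alpha\leq\lh(s)$. If a function extends
$G_M(s)$ for arbitrarily long $s$, then it is not in $M$.

For a slalom $\varphi:Q\longrightarrow[Q]^{\leq\kappa}$ and $s\in Q$, let
$T_\varphi(s)$ be the smallest subset of $Q$ which
\begin{itemize}
\item contains $s$,
\item contains every $t'\in\varphi(t)$ with $t\vtl t'$ whenever it contains $t$,
  and
\item is closed under unions of non-empty chains of length $<\kappa$.
\end{itemize}
As $\kappa^{<\kappa}=\kappa$, we have $|T_\varphi(s)|\leq\kappa$. Let $Y^*$ be the
set of partial functions from $Q$ to $Q$ of size at most $\kappa$, so
$|Y^*|=\lambda$. Define $G^\varphi_M:Q\longrightarrow Y^*$ by
$G^\varphi_M(s)=G_M\rest T_\varphi(s)$.

Given $\varphi$ and a slalom $\psi:Q\longrightarrow[Y^*]^{\leq\kappa}$, we define
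$f_{\varphi,\psi}\in{}^\lambda\lambda$. For $s\in Q$, let
$\langle h_i:i<\kappa\rangle$ list, with repetitions allowed, the identity of
$T_\varphi(s)$ and all $h\in\psi(s)$ which map $T_\varphi(s)$ into itself and
satisfy $t\trianglelefteq h(t)$ for all $t\in T_\varphi(s)$. Put $s_0=s$ and
$s_{i+1}=h_i(s_i)$, and take unions at limit $i<\kappa$. All the $s_i$ belong to
$T_\varphi(s)$. Let $s^*=(\bigcup_{i<\kappa}s_i)\conc\langle0\rangle$. Starting
from the empty sequence, iterate the operation $s\mapsto s^*$ $\lambda$ times,
taking unions at limit stages. The union of the resulting chain is
$f_{\varphi,\psi}$. We claim that
\begin{enumerate}
\item[$(\circledast)_2$] if $\varphi$ captures $G_M$ and $\psi$ captures
  $G^\varphi_M$, then $f_{\varphi,\psi}\notin M$.
\end{enumerate}
Indeed, let $s$ be a sufficiently long member of the chain. Every member of
$T_\varphi(s)$ extends $s$, so $G_M$ maps $T_\varphi(s)$ into itself. Also
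$G_M\rest T_\varphi(s)\in\psi(s)$, so this restriction is one of the $h_i$. Then
$G_M(s_i)=s_{i+1}\vtl f_{\varphi,\psi}$ and $\lh(s_i)\geq\lh(s)$. This proves
$(\circledast)_2$.

Given fewer than $\gb_\lambda$ meager sets $M$, use $(\circledast)_1$ to find
$\varphi$ capturing all the $G_M$, and then $\psi$ capturing all the
$G^\varphi_M$. The function $f_{\varphi,\psi}$ lies in none of these sets, so
$\gb_\lambda\leq\cov(\bM)$. Next, let $\varphi$ and $\psi$ range over the families
of size $\gd_\lambda$ given by $(\circledast)_1$ for $Y=Q$ and $Y=Y^*$. By
$(\circledast)_2$, the functions $f_{\varphi,\psi}$ form a non-meager set, so
$\non(\bM)\leq\gd_\lambda$. The last assertion follows from \ref{known}.
\end{proof}

Thus for $\lambda=\aleph_1$, under CH, both $\non(\bM)$ and $\cov(\bM)$ lie
between $\add(\bM)=\gb_\lambda$ and $\gd_\lambda=\cof(\bM)$. By \ref{omegaone},
every assignment of regular values above $\lambda$ which respects this and
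satisfies $\non(\bM)\leq\cov(\bM)$ can be forced over a model of GCH. Our method
does not reach the opposite order.

\begin{problem}
Is CH consistent with $\cov({\bf M}_{\aleph_1})<\non({\bf M}_{\aleph_1})$?
\end{problem}

\begin{problem}
Does the conclusion of \ref{zfc} hold when $\lambda=\kappa^+=2^\kappa$ and
$\kappa$ is singular?
\end{problem}

\end{document}
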